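\documentclass{amsart}
\usepackage[top=50pt,bottom=57pt,left=76pt,right=76pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}

\title[Automatic continuity for unitary groups of factors]{Automatic continuity
for unitary groups of factors, and derivations of the free group factors}
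\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study when every homomorphism from the unitary group $\U(M)$ of a factor
  $M$ with separable predual to a separable group is continuous. Our method is
  a sequential form of property \textbf{X}, a tool introduced for monoids by
  Elliott, Jonu\v{s}as, Mesyan, Mitchell, Morayne, and P\'eresse.

  We show that $\U(M)$, and the monoid of contractions of $M$, have automatic
  continuity whenever $M$ is infinite. This extends Tsankov's theorem from
  $B(\ell^2)$ to all factors of types $\mathrm{II}_\infty$ and $\mathrm{III}$.
  In type $\mathrm{II}_1$ the same method shows that a homomorphism is
  continuous as soon as it is norm continuous.

  The last hypothesis cannot be removed: the unitary group of every free group
  factor has a discontinuous homomorphism to a Polish group. To construct it,
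  we prove that the free difference quotients extend to derivations of the
  whole von Neumann algebra $L(\F_n)$. In particular, the first $L^2$-Betti
  number of $L(\F_n)$, in the sense of Connes and Shlyakhtenko, is at least
  $n-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Summary of main theorems and background}

A \textit{factor} is a von Neumann algebra with centre $\C$. All factors in
this paper have separable predual. The unitary group $\U(M)$ of a factor $M$ is
a Polish group in the strong topology, and the unit ball $(M)_1$ is a Polish
monoid in the strong$^*$ topology. A topological group has \textit{automatic
continuity} if all of its homomorphisms to separable topological groups are
continuous. For a monoid, the targets are the second countable topological
semigroups.

Our subject is the question of which unitary groups $\U(M)$ have automatic
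continuity. Those of matrix algebras do not, since the determinant can be
followed by a discontinuous automorphism of the circle. Our answers in infinite
dimensions are collected in the next theorem and in Table~\ref{table-main}.

\begin{theorem}\label{thm-main}
  Let $M$ be a factor. Then the following hold:
  \begin{enumerate}[\rm (i)]
    \item if $M$ is infinite, then $\U(M)$ and $(M)_1$ have automatic
      continuity;
    \item if $M$ is of type $\mathrm{II}_1$, then a homomorphism from $\U(M)$
      to a separable group is continuous if and only if it is continuous for
      the norm topology;
    \item if $M$ is an interpolated free group factor $L(\F_r)$, where
      $1<r\leq\infty$, then none of $\U(M)$, its quotient $\PU(M)$ by the
      scalars, and $(M)_1$ has automatic continuity.
  \end{enumerate}
\end{theorem}

\begin{table}[h]
  \begin{tabular}{l|c|c|l}
    $M$ & $\U(M)$ & $(M)_1$ & \\ \hline
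    type $\mathrm{I}_\infty$ & yes \cite{Tsankov} & yes &
      \S\ref{section-infinite}\\
    type $\mathrm{II}_\infty$ & yes & yes & \S\ref{section-infinite}\\
    type $\mathrm{III}$ & yes & yes & \S\ref{section-infinite}\\
    $L(\F_r)$, $1<r\leq\infty$ & no & no & \S\ref{subsection-discontinuous}\\
    hyperfinite, type $\mathrm{II}_1$ & ? & ? & \S\ref{subsection-questions}
  \end{tabular}
  \medskip
  \caption{Automatic continuity for unitary groups and monoids of contractions.}
  \label{table-main}
\end{table}

The modern theory of automatic continuity for Polish groups grew out of the
small index property of the symmetric group~\cite{DNT} and the work of Kechris
and Rosendal on ample generics~\cite{KR}. Automatic continuity was subsequently
proved for ergodic full groups by Kittrell and Tsankov~\cite{KT}, for the
automorphism group of the Lebesgue measure by Ben Yaacov, Berenstein, and
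Melleray~\cite{BBM}, for $\U(\ell^2)$ by Tsankov~\cite{Tsankov}, and for the
isometry group of the Urysohn space by Sabok~\cite{Sabok}; see also~\cite{RS}.
For a $\mathrm{II}_1$ factor $M$, Dowerk and Thom~\cite{DT} proved that every
homomorphism from $\PU(M)$ to a Polish group with a compatible bi-invariant
metric is continuous. This left open whether the restriction on the target is
needed. Theorem~\ref{thm-main}(iii) shows that it is. As far as we know, the
problem had not been decided for any factor of type $\mathrm{II}$ or
$\mathrm{III}$.

Our starting point is the paper~\cite{EJMMMP} of Elliott, Jonu\v{s}as, Mesyan,
Mitchell, Morayne, and P\'eresse. Their \textit{property \textbf{X}} transfers
automatic continuity from a group to a larger monoid. One writes the elements
near a given point as products $ftg$, in which $f$ and $g$ are fixed and $t$
varies in the group. Versions with longer products are used in~\cite{PS, BE}.
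We allow the fixed elements to depend on a convergent sequence. This lets us
transfer automatic continuity from one group to a much larger one, and it
proves parts (i) and (ii) of Theorem~\ref{thm-main}.

Part (ii) shows that a counterexample in type $\mathrm{II}_1$ has to be
discontinuous already for the norm. Constructing one requires a further tool,
which is our second main theorem. If $M$ is a $\mathrm{II}_1$ factor, then
$\cU$ denotes the algebra of operators affiliated with
$\cN=M\mathbin{\overline\otimes}M^{\op}$. It is an $M$-bimodule under
$a\cdot\zeta\cdot b=(a\otimes b^{\op})\zeta$.

\begin{theorem}\label{thm-derivations}
  Let $2\leq n\leq\infty$, and let $M=L(\F_n)$ be generated by a free family of
  standard semicircular elements $x_1,x_2,\ldots$. Then the following hold:
  \begin{enumerate}[\rm (i)]
    \item for every choice of $\zeta_1,\zeta_2,\ldots\in\cU$ there is a
      derivation $D\colon M\to\cU$ with $D(x_i)=\zeta_i$ for all $i$;
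    \item some derivation $M\to\cU$ is not continuous from the norm topology to
      the measure topology;
    \item the first $L^2$-Betti number of $M$ satisfies
      $\beta_1^{(2)}(M)\geq n-1$.
  \end{enumerate}
\end{theorem}

The $L^2$-Betti numbers of finite von Neumann algebras were introduced by Connes
and Shlyakhtenko~\cite{CS}. Thom~\cite{Thom} showed that $\beta_1^{(2)}(M)$ is
the dimension over $\cN$ of the module of derivations $M\to\cU$ modulo the inner
ones. Popa and Vaes~\cite{PV} proved that every derivation which is continuous
in the sense of (ii) is inner. To our knowledge it has remained open whether
$\beta_1^{(2)}(M)\neq0$ for any $\mathrm{II}_1$ factor $M$.

We do not decide automatic continuity for the hyperfinite $\mathrm{II}_1$
factor, and we do not determine the exact value of $\beta_1^{(2)}(L(\F_n))$ for
finite $n$.

\subsection{Preliminaries}

We refer to~\cite{Takesaki} for von Neumann algebras. If $p$ is a projection in
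$M$, then
\[
  \U(p)=\{u\in\U(M): u(1-p)=1-p\}
\]
is the group of unitaries \textit{supported on} $p$. A sequence in a topological
group is \textit{null} if it converges to the identity, and
$[a,b]=aba^{-1}b^{-1}$. We write $\N=\{0,1,\ldots\}$, but sequences are indexed
from $1$.

In an infinite factor any two infinite projections are equivalent, and every
infinite projection is the sum of two infinite projections. Hence a partial
isometry in $pMp$ extends to an element of $\U(p)$ whenever its initial and
final projections both have infinite complements in $p$.

A \textit{system of blocks} in $M$, indexed by a countably infinite set $I$, is
a system of matrix units $(e_{ij})_{i,j\in I}$ with $\sum_i e_{ii}=1$. Such
systems exist in every infinite factor. A system of blocks gives a unital copy
of $B(\ell^2(I))$ in $M$, and so a continuous homomorphism
$\U(\ell^2(I))\to\U(M)$. In particular, permutations of $I$ may be regarded as
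unitaries in $M$. We write $e_S=\sum_{i\in S}e_{ii}$ for $S\subseteq I$.

Let $[E_0]$ be the group of measure preserving transformations of $2^\N$, with
the coin tossing measure $\mu$, that change only finitely many coordinates of
almost every point. It carries the metric $\mu(\{z:gz\neq hz\})$. We use the
following two known cases of automatic continuity.

\begin{theorem}[\cite{Tsankov, KT}]\label{thm-known}
  The group $\U(\ell^2)$ with the strong topology, and the group $[E_0]$, have
  automatic continuity.
\end{theorem}

\section{Property \textbf{X}}\label{section-property-x}

Following~\cite[Section 3]{EJMMMP}, a topological semigroup $S$ has
\textit{property \textbf{X} with respect to} $A\subseteq S$ if each $s\in S$ has
a factorisation $s=ftg$, with $f,g\in S$ and $t\in A$, such that $f(B\cap A)g$
is a neighbourhood of $s$ whenever $B$ is a neighbourhood of $t$. If, in
addition, $A$ is a subgroup with automatic continuity, then $S$ has automatic
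continuity~\cite[Theorem 3.1(iv) and Proposition 4.1]{EJMMMP}.

If $S$ is a group, then this definition forces $A$ to have non-empty interior,
and so we modify it. Let $G$ be a Polish group. We call $(u_n)$ a
\textit{sandwich sequence} in $G$ if
\[
  u_n=f_0\,\iota_1(t_{1,n})\,f_1\cdots\iota_k(t_{k,n})\,f_k
  \quad\text{for all }n,
\]
where the following data are independent of $n$:
\begin{itemize}
  \item elements $f_0,\ldots,f_k\in G$ with $f_0\cdots f_k=1$;
  \item continuous homomorphisms $\iota_i\colon A_i\to G$ from groups $A_i$ with
    automatic continuity;
\end{itemize}
and each $(t_{i,n})_n$ is null in $A_i$. Subsequences and termwise products of
sandwich sequences are sandwich sequences. We say that $G$ has
\textit{sequential property \textbf{X}} if every null sequence in $G$ has a
sandwich subsequence.

\begin{theorem}\label{thm-transfer}
  Let $\phi$ be a homomorphism from a Polish group $G$ to a separable
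  topological group. Then the following hold:
  \begin{enumerate}[\rm (i)]
    \item $\phi$ maps sandwich sequences to null sequences;
    \item if $G$ has sequential property \textbf{X}, then $\phi$ is continuous.
  \end{enumerate}
\end{theorem}
\begin{proof}
  \textbf{(i).} Every $\phi\circ\iota_i$ is continuous, and so
  $\phi(u_n)\to\phi(f_0\cdots f_k)=1$.
  \medskip

  \noindent\textbf{(ii).} If $\phi$ is discontinuous, then the image of some
  null sequence avoids a neighbourhood of the identity. By part (i), this
  sequence has no sandwich subsequence.
\end{proof}

The next lemma divides our task into two parts. It is a form of the
non-commutative Egorov theorem; see~\cite[Section II.4]{Takesaki}.

\begin{lem}\label{lem-split}
  Every null sequence in $\U(M)$ has a subsequence of the form $(v_nw_n)$, where
  $\|v_n-1\|\to0$ and $w_n\in\U(p_n)$ for some projections $p_n\downarrow0$.
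\end{lem}
\begin{proof}
  Represent $M$ with a separating vector $\Omega$, and pass to a subsequence
  $(u_n)$ with $\|(u_n-1)\Omega\|\leq4^{-n}$. The quadratic form
  $\psi\mapsto\sum_n4^n\|(u_n-1)\psi\|^2$ is closed, is finite on the dense
  subspace $M'\Omega$, and is invariant under the unitaries of $M'$. It is
  therefore the form of a positive self-adjoint operator affiliated with $M$.
  Let $q_n$ be the spectral projection of this operator for $[0,n]$. Then
  $q_n\uparrow1$ and $\|(u_n-1)q_n\|^2\leq n4^{-n}$.

  We set $q_n'=u_nq_nu_n^*$ and $s_n=u_nq_n+(1-q_n')(1-q_n)$. Since
  \[
    s_n-1=(u_n-1)q_n-q_n'(1-q_n)
    \quad\text{and}\quad
    \|q_n'(1-q_n)\|=\|(1-q_n)(u_n-1)q_n\|,
  \]
  we have $\|s_n-1\|\to0$. Discarding finitely many terms, we may define
  unitaries $v_n=s_n|s_n|^{-1}$, and $\|v_n-1\|\to0$. From $s_n^*s_nq_n=q_n$ we
  obtain $v_nq_n=s_nq_n=u_nq_n$. Thus $w_n=v_n^*u_n$ is supported on
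  $p_n=1-q_n$.
\end{proof}

\section{Infinite factors}\label{section-infinite}

The following theorem contains Theorem~\ref{thm-main}(i).

\begin{theorem}\label{thm-infinite}
  Let $M$ be an infinite factor. Then the following hold:
  \begin{enumerate}[\rm (i)]
    \item $\U(M)$ has sequential property \textbf{X};
    \item $(M)_1$ has property \textbf{X} with respect to $\U(M)$;
    \item $\U(M)$ and $(M)_1$ have automatic continuity.
  \end{enumerate}
\end{theorem}

Its proof uses three lemmas, in each of which $M$ is an infinite factor. The
first is modelled on a lemma of Dixon, Neumann, and Thomas~\cite{DNT} about
symmetric groups.

\begin{lem}\label{lem-three}
  Let $e_1,e_2,e_3$ be infinite projections with sum $1$, and let
  $G_i=\U(1-e_i)$. Then $\U(M)=G_1G_3G_1G_3$.
\end{lem}
\begin{proof}
  We first show that a self-adjoint element $h$ of an infinite factor commutes
  with a projection $e$ such that $e$ and $1-e$ are infinite. Let $\chi$ be the
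  spectral measure of $h$. By compactness, there is $\lambda\in\R$ such that
  $\chi(O)$ is infinite for every neighbourhood $O$ of $\lambda$. If some
  $1-\chi(O)$ is infinite too, then we are done. If $\chi(\{\lambda\})$ is
  infinite, then we split it into two infinite projections. In the remaining
  case, $\chi(\R\setminus\{\lambda\})$ is infinite and is a sum of finite
  spectral projections. The factor is then semifinite, and we divide these
  projections into two families of infinite total trace.

  Let $u\in\U(M)$ and $x=(1-e_1)ue_1$. By the previous paragraph, applied to
  $x^*x\in e_1Me_1$, we can write $e_1=e'+e''$, where $e'$ and $e''$ are
  infinite and commute with $x^*x$. The range projections of $xe'$ and $xe''$
  are orthogonal, and so at least one of them has infinite complement in
  $1-e_1$. Call it $q$, and let $e_0\in\{e',e''\}$ be the corresponding
  projection.

  There is $v_1\in G_1$ such that $v_1qv_1^*$ is a subprojection of $e_2$ with
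  infinite complement in $e_2$. The partial isometry $v_1ue_0$ has initial
  projection $e_0$, and its final projection is below $e_1+v_1qv_1^*$. Both
  have infinite complements in $1-e_3$, and so $v_2v_1ue_0=e_0$ for some
  $v_2\in G_3$. Finally, choose $v_3\in G_3$ with $v_3e_0v_3^*=e_1$. Then
  $v_3v_2v_1uv_3^*\in G_1$, and hence $u\in G_1G_3G_1G_3$.
\end{proof}

The commutator in the next proof is a device familiar from Galvin's work on
permutations~\cite{Galvin}.

\begin{lem}\label{lem-tail}
  Let $(e_{ij})_{i,j\in I}$ be a system of blocks, and let
  $S_1\supseteq S_2\supseteq\cdots$ be infinite subsets of $I$ with empty
  intersection. If $w_n\in\U(e_{S_n})$ for all $n$, then $(w_n)$ is a sandwich
  sequence.
\end{lem}
\begin{proof}
  Partition $I$ into sets $I_1,I_2,I_3$, each of which has infinite intersection
  with every $S_n$. By Lemma~\ref{lem-three}, applied in the factors
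  $e_{S_n}Me_{S_n}$, we may assume that $w_n\in\U(e_{T_n})$ for all $n$, where
  $T_n=S_n\setminus I_c$ and $c\in\{1,3\}$ is fixed.

  Choose pairwise disjoint infinite sets $R_{n,i}\subseteq S_n\cap I_c$, for
  $n\geq1$ and $i\in\Z$. Let $\sigma_n$ be an involution of $I$ that exchanges
  $T_n$ with $R_{n,0}$ and fixes all other points. Let $\rho_n$ be a permutation
  that maps each $R_{n,i}$ onto $R_{n,i+1}$ and fixes all other points. Both
  move only points of $S_n$, and so $(\sigma_n)$ and $(\rho_n)$ are null in
  $\U(\ell^2(I))$.

  The unitary $\rho_n^i\sigma_nw_n\sigma_n\rho_n^{-i}$ is supported on
  $e_{R_{n,i}}$. Hence the product
  \[
    a=\prod_{n\geq1}\prod_{i\geq0}\rho_n^i\sigma_nw_n\sigma_n\rho_n^{-i}
  \]
  converges strongly to a unitary. Conjugating $a$ by $\rho_n$ deletes the
  factor with index $(n,0)$ and leaves the product otherwise unchanged.
  Therefore
  \[
    w_n=\sigma_n\,a\,\rho_n\,a^{-1}\,\rho_n^{-1}\sigma_n,
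  \]
  which is a sandwich sequence by Theorem~\ref{thm-known}.
\end{proof}

\begin{lem}\label{lem-norm}
  If $v_n\in\U(M)$ and $\|v_n-1\|\to0$, then $(v_n)$ has a sandwich subsequence.
\end{lem}
\begin{proof}
  Fix a system of blocks indexed by $I=\N\times\N$, and let
  $S_n=\{(i,j):i\geq n\}$. For each $n\geq1$, both $S_n$ and its complement are
  infinite. So there is a unital copy of $M_2(\C)$ in $B(\ell^2(I))$ in which
  $e_{S_n}$ is a projection $q_0$ of rank one. We write $M=M_2(\C)\otimes N$
  accordingly.

  The projections of rank one in any neighbourhood of $q_0$ span $M_2(\C)^{\sa}$.
  We can therefore choose unitaries $r_{1,n},\ldots,r_{4,n}\in M_2(\C)$ with
  $\|r_{i,n}-1\|<1/n$ such that the projections $q_i=r_{i,n}q_0r_{i,n}^*$ form a
  basis of $M_2(\C)^{\sa}$. Then $M^{\sa}=\bigoplus_{i=1}^4q_i\otimes N^{\sa}$.
  Hence the map
  \[
    (h_1,\ldots,h_4)\longmapsto\prod_{i=1}^4\exp(\sqrt{-1}\,q_i\otimes h_i)
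  \]
  from $(N^{\sa})^4$ to the Banach--Lie group $\U(M)$ has invertible derivative
  at $0$. By the inverse function theorem, there is $\varepsilon_n>0$ such that
  every unitary $v$ with $\|v-1\|<\varepsilon_n$ has the form
  \[
    v=\prod_{i=1}^4r_{i,n}w_{i,n}r_{i,n}^*,\qquad w_{i,n}\in\U(e_{S_n}).
  \]
  Pass to a subsequence with $\|v_n-1\|<\varepsilon_n$, and factorise each $v_n$
  in this way. The sequences $(r_{i,n})_n$ are null in $\U(\ell^2(I))$, and the
  sequences $(w_{i,n})_n$ are sandwich sequences by Lemma~\ref{lem-tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-infinite}]
  \textbf{(i).} By Lemmas~\ref{lem-split} and~\ref{lem-norm}, it suffices to
  show that $(w_n)$ is a sandwich sequence whenever $w_n\in\U(p_n)$ and
  $p_n\downarrow0$. We may assume that $p_n\neq0$ for all $n$. Let $q_n=1-p_n$.

  We claim that there are projections $0=F_0<F_1<\cdots$ with supremum $1$ and
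  pairwise equivalent differences, such that each $F_i$ is below some $q_n$. In
  type $\mathrm{III}$, let $F_1,F_2,\ldots$ be the distinct non-zero $q_n$. In
  the semifinite case, decompose $q_1,q_2-q_1,\ldots$ to write $1$ as the sum of
  a sequence of finite projections, each below some $q_n$. The traces of the
  partial sums tend to infinity. Refining the chain of partial sums, we find
  $F_i$ of trace $i$, where minimal projections have trace $1$ in type
  $\mathrm{I}_\infty$. This proves the claim.

  There is a system of blocks indexed by $\N$ with $e_{ii}=F_{i+1}-F_i$. The sets
  $S_n=\{i:F_{i+1}\not\leq q_n\}$ are cofinite, decreasing, and have empty
  intersection. Since $p_n\leq e_{S_n}$, Lemma~\ref{lem-tail} applies.
  \medskip

  \noindent\textbf{(ii).} Choose isometries $s_1,s_2\in M$ with
  $s_1s_1^*+s_2s_2^*=1$. For $x\in(M)_1$, the Halmos dilation~\cite{Halmos}
  \[
    t_x=s_1xs_1^*+s_1(1-xx^*)^{1/2}s_2^*+s_2(1-x^*x)^{1/2}s_1^*-s_2x^*s_2^*
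  \]
  is unitary, satisfies $x=s_1^*t_xs_1$, and depends continuously on $x$. If $B$
  is a neighbourhood of $t_x$, then $\{y:t_y\in B\}$ is a neighbourhood of $x$
  contained in $s_1^*(B\cap\U(M))s_1$.
  \medskip

  \noindent\textbf{(iii).} For $\U(M)$, use part (i) and
  Theorem~\ref{thm-transfer}. For $(M)_1$, use part (ii) and the result
  of~\cite{EJMMMP} quoted at the start of Section~\ref{section-property-x}.
\end{proof}

\section{Factors of type \texorpdfstring{$\mathrm{II}_1$}{II1}}

Throughout this section, $M$ is a $\mathrm{II}_1$ factor with trace $\tau$.

\subsection{Reduction to the norm topology}

There is now no room for infinitely many copies of a projection, and so we
replace $\U(\ell^2)$ by $[E_0]$. We use Broise's theorem~\cite{Broise} that
every unitary in a $\mathrm{II}_1$ factor is a product of a bounded number of
symmetries, the bound being absolute; see also~\cite{DT}. A symmetry $1-2q$ is
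the commutator of two elements of $\U(q)$ that anticommute in $qMq$. So every
unitary is also a product of a bounded number of commutators.

\begin{proof}[Proof of Theorem~\ref{thm-main}(ii)]
  The norm topology is finer than the strong topology, which gives one
  implication. For the other, by Theorem~\ref{thm-transfer}(i) and
  Lemma~\ref{lem-split}, it suffices to find a sandwich subsequence of $(w_n)$
  when $w_n\in\U(p_n)$ and $p_n\downarrow0$.

  Extend $(p_n)$ to a maximal chain of projections, and let $f_j$ be the member
  of trace $2^{-j}$. Passing to a subsequence, we may assume that
  $w_n\in\U(f_{n+2})$. By Broise's theorem, we may also assume that
  $w_n=[a_n,b_n]$ with $a_n,b_n\in\U(f_{n+2})$.

  By repeated halving, there is a unital tower
  $M_2(\C)\subseteq M_4(\C)\subseteq\cdots$ in $M$, whose matrix units are
  indexed by binary words, such that $f_j$ is the diagonal unit of the word
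  $0^j$. The tower generates a copy of the von Neumann algebra of $E_0$, and so
  we obtain a continuous homomorphism $[E_0]\to\U(M)$. Consider the involutions
  in $[E_0]$ that exchange the following prefixes and fix all other points:
  \[
    \sigma_n\colon0^{n+2}\leftrightarrow1^n00,\qquad
    \sigma_n'\colon0^{n+2}\leftrightarrow1^n01,\qquad
    \rho_n\colon1^n00\leftrightarrow1^n01.
  \]
  These form null sequences. The cylinders of the words $1^n00$ and $1^n01$ are
  pairwise disjoint, and so
  \[
    a=\prod_n\sigma_na_n\sigma_n\quad\text{and}\quad
    b=\prod_n\sigma_n'b_n\sigma_n'
  \]
  are commuting unitaries. Conjugating $b$ by $\rho_n$ replaces its $n$th factor
  by $\sigma_nb_n\sigma_n$ and leaves the others alone. Hence
  \[
    w_n=\sigma_n[a,\rho_nb\rho_n]\sigma_n
    =\sigma_n\,a\,\rho_n\,b\,\rho_n\,a^{-1}\rho_n\,b^{-1}\rho_n\sigma_n.
  \]
  Since $aba^{-1}b^{-1}=1$, this is a sandwich sequence by
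  Theorem~\ref{thm-known}.
\end{proof}

\subsection{Near-critical values of polynomials}

In this section we prove a quantitative version of Sard's theorem, in the spirit
of Yomdin~\cite{Yomdin}. What matters for us is that the constant is only
exponential in the dimension. The proof rests on the classical fact that the
graph of a differential is Lagrangian. We write $\kappa_j$ for the volume of the
Euclidean unit ball in $\R^j$.

\begin{lem}\label{lem-sard}
  Let $\Phi(X,W)$ be a polynomial of degree at most $d\geq1$ on
  $\R^a\times\R^b$, and put $\xi=\nabla_X\Phi$ and $\eta=\nabla_W\Phi$. For
  $\rho,t>0$, let
  \[
    \Sigma=\{(X,W):\|X\|\leq\rho,\ \|W\|\leq\rho,\ \|\eta(X,W)\|\leq t\rho\}.
  \]
  If $J\subseteq\{1,\ldots,a\}$ has $j\geq1$ elements, and
  $\pi_J=(X,\xi_J)\colon\R^{a+b}\to\R^{a+j}$, then
  \[
    \vol(\pi_J(\Sigma))\leq
    2^b(2d)^{a+b+j}(6t)^j\rho^{a+j}\kappa_{a-j}\kappa_j^2.
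  \]
\end{lem}
\begin{proof}
  Define a polynomial map $G\colon\R^{a+b+j}\to\R^b$, of degree at most $2d$, by
  \[
    G(X,W,\mu)=\nabla_W\big(\|W\|^2+t^{-2}\|\eta\|^2
      -\langle\mu,\xi_J\rangle\big).
  \]
  By Sard's theorem, $G$ has a regular value $v$ with $\|v\|\leq\rho$. Then
  $Z=G^{-1}(v)$ is a smooth manifold of dimension $a+j$, possibly empty. Let
  \[
    Z_0=\{(X,W,\mu)\in Z:\|X\|\leq\rho,\ \|W\|\leq3\rho,\ \|\eta\|\leq2t\rho\}.
  \]

  Suppose that $(X_0,z)\in\pi_J(\Sigma)$ is a regular value of $\pi_J$. The
  function
  \[
    W\longmapsto\|W\|^2+t^{-2}\|\eta(X_0,W)\|^2-\langle v,W\rangle
  \]
  attains a minimum on the closed set $\{W:\xi_J(X_0,W)=z\}$, and this minimum
  is at most $3\rho^2$. At a minimiser we therefore have
  $(\|W\|-\rho/2)^2+t^{-2}\|\eta\|^2\leq13\rho^2/4$, so that $\|W\|\leq3\rho$
  and $\|\eta\|\leq2t\rho$. Regularity means that the derivative of $\xi_J$ with
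  respect to $W$ has rank $j$. Hence there is a Lagrange multiplier $\mu$ with
  $(X_0,W,\mu)\in Z_0$. By Sard's theorem again, the image of $Z_0$ under
  $(X,\xi_J)$ contains almost every point of $\pi_J(\Sigma)$, and so
  \begin{equation}\label{eq-area}
    \vol(\pi_J(\Sigma))\leq\int_{Z_0}|dX\wedge d\xi_J|.
  \end{equation}
  Here $dX$, $d\xi_J$, and similar symbols denote wedge products of the
  differentials of the indicated coordinates.

  Put $\theta_1=\sum_{i=1}^a dX_i\wedge d\xi_i$ and
  $\theta_2=\sum_{i=1}^b dW_i\wedge d\eta_i$. Since $d(d\Phi)=0$, we have
  $\theta_1=-\theta_2$. If $J^c$ is the complement of $J$, then
  \begin{equation}\label{eq-forms}
    dX\wedge d\xi_J=\pm\,dX_{J^c}\wedge\frac{\theta_1^j}{j!}
    =\pm\,dX_{J^c}\wedge\frac{\theta_2^j}{j!}
    =\sum_{K}\pm\,dX_{J^c}\wedge dW_K\wedge d\eta_K,
  \end{equation}
  where $K$ ranges over the $j$-element subsets of $\{1,\ldots,b\}$.

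  Fix $K$, and consider the map $(X_{J^c},W_K,\eta_K)\colon Z\to\R^{a+j}$. The
  fibre over a regular value consists of non-degenerate solutions of $a+b+j$
  equations of degree at most $2d$ in $a+b+j$ unknowns. By B\'ezout's theorem,
  it has at most $(2d)^{a+b+j}$ points. The image of $Z_0$ lies in a product of
  balls of dimensions $a-j,j,j$ and radii $\rho,3\rho,2t\rho$. The area formula
  now gives
  \[
    \int_{Z_0}|dX_{J^c}\wedge dW_K\wedge d\eta_K|
    \leq(2d)^{a+b+j}(6t)^j\rho^{a+j}\kappa_{a-j}\kappa_j^2.
  \]
  There are at most $2^b$ sets $K$, and the lemma follows from \eqref{eq-area}
  and \eqref{eq-forms}.
\end{proof}

\subsection{Derivations of the free group factors}

In this section, $M$ and its generators $x_i$ are as in
Theorem~\ref{thm-derivations}. We use the following standard facts.
\begin{enumerate}[(a)]
  \item The algebra $\cU$ is a Polish $*$-algebra in the topology of convergence
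    in measure~\cite{Nelson}. It is a regular ring, and it is injective as a
    left module over itself~\cite{Berberian}.
  \item Let $X_1^{(k)},X_2^{(k)},\ldots$ be independent $k\times k$ GUE matrices,
    with density proportional to $\exp(-\frac k2\Tr X^2)$. Almost surely, as
    $k\to\infty$, their joint moments converge to those of $x_1,x_2,\ldots$ and
    $\|X_i^{(k)}\|\to2$ for every $i$; see~\cite{Voiculescu}
    and~\cite[Chapter 5]{AGZ}.
\end{enumerate}

For a non-commutative polynomial $P$ and a tuple $z$ in $M$, we define
$\partial_iP(z)\in\cN$ by linearity from the rule
\[
  \partial_iP(z)=\sum_{P=QZ_iQ'}Q(z)\otimes Q'(z)^{\op}
\]
for monomials. Every derivation $D\colon M\to\cU$ satisfies
$D(P(z))=\sum_i\partial_iP(z)D(z_i)$.

The next proposition says that polynomial relations with other elements of $M$
impose no constraint on the values $D(x_i)$. The idea of comparing Jacobians
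over $\cN$ with the size of sets of matrix approximants comes from free entropy
theory; see~\cite{CS} and, especially, Jung's rank theorem~\cite{Jung}. Here we
have to eliminate the auxiliary variables, and Lemma~\ref{lem-sard} is designed
for that purpose.

\begin{prop}\label{prop-jacobian}
  Let $x=(x_1,\ldots,x_h)$ be finitely many of the semicircular generators, let
  $y\in M^m$, and let $P=(P_1,\ldots,P_l)$ be non-commutative polynomials with
  $P(x,y)=0$. Let $A\in M_{l\times h}(\cN)$ and $B\in M_{l\times m}(\cN)$ be the
  matrices of partial derivatives of $P$ at $(x,y)$ with respect to $x$ and $y$,
  respectively. If $L\in\cU^{1\times l}$ and $LB=0$, then $LA=0$.
\end{prop}
\begin{proof}
  Suppose that $LB=0$ and $LA\neq0$.
  \medskip

  \noindent\textbf{Step 1: a spectral condition.}
  Let $e\in M_l(\cN)$ be the projection onto the kernel of $B^*$. By regularity,
  $1-e=BB'$ for some matrix $B'$ over $\cU$. Hence $L=Le$, and so $eA\neq0$.
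  Choose $c>0$ such that the spectral projection $f\leq e$ of $eAA^*e$ for
  $[2c,\infty)$ is non-zero. Let $\delta>0$ be the trace of $f$, where the
  identity of $M_l(\cN)$ has trace $l$. For $0<t<1$, we define
  \[
    H_t=AA^*-t^{-2}BB^*.
  \]
  Then $fH_tf\geq2cf$. So $f$ has zero meet with the spectral projection of $H_t$
  for $(-\infty,c]$. It follows that, for every $t$,
  \begin{equation}\label{eq-spectral}
    \text{the spectral projection of $H_t$ for $(c,\infty)$ has trace at least }
    \delta.
  \end{equation}

  \noindent\textbf{Step 2: few matrices satisfy this condition.}
  We equip tuples in $M_k=M_k(\C)$ with the inner product given by the
  unnormalised trace, and write $|\cdot|$ for the resulting Euclidean norm. For
  $X\in(M_k^{\sa})^h$ and $Y\in M_k^m$, let
  \[
    A(X,Y)\colon M_k^h\to M_k^l\quad\text{and}\quad
    B(X,Y)\colon M_k^m\to M_k^l
  \]
  be the partial derivatives of the polynomial map $P$. They are given by the
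  same formulas as $A$ and $B$, with $u\otimes v^{\op}$ acting as
  $Z\mapsto uZv$. Define $H_t(X,Y)$ from them as in Step~1.

  Fix $R\geq3$ with $\|y_i\|\leq R$ for all $i$. There is a constant $R_1$,
  independent of $k$, that bounds the operator norm of $A(X,Y)$ whenever all the
  $X_i$ and $Y_i$ have operator norm at most $R$. Let $\cB_k(t)$ be the compact
  set of those $X\in(M_k^{\sa})^h$ for which some $Y\in M_k^m$ satisfies:
  \begin{enumerate}[(1)]
    \item $\|X_i\|\leq R$ and $\|Y_i\|\leq R$ for all $i$;
    \item $|P(X,Y)|\leq t\sqrt k$;
    \item at least $j=\lceil\delta k^2/2\rceil$ eigenvalues of $H_t(X,Y)$,
      counted with multiplicity, are at least $c$.
  \end{enumerate}
  We claim that there is a constant $C$, independent of $k$ and $t$, such that
  \begin{equation}\label{eq-probability}
    \mathbb{P}\big((X_1^{(k)},\ldots,X_h^{(k)})\in\cB_k(t)\big)
    \leq(Ct^{\delta/2})^{k^2}.
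  \end{equation}

  We will apply Lemma~\ref{lem-sard} to the real polynomial
  \[
    \Phi(X,W)=\re\sum_{i=1}^l\Tr\big(\Lambda_i^*P_i(X,Y)\big),
    \qquad W=(Y,\Lambda)\in M_k^m\times M_k^l,
  \]
  written in orthonormal coordinates. Here $a=hk^2$ and $b=2(m+l)k^2$, and the
  degree is bounded by some $d$ independent of $k$. The gradients are
  \[
    \xi=\re\big(A(X,Y)^*\Lambda\big)\quad\text{and}\quad
    \eta=\big(B(X,Y)^*\Lambda,\ P(X,Y)\big),
  \]
  where the real part of a tuple of matrices is its self-adjoint part. We take
  $\rho=C_0\sqrt k$, where $C_0=R\sqrt{h+m}+R_1+1$.

  Let $X\in\cB_k(t)$, let $Y$ be a witness, and abbreviate $A_0=A(X,Y)$ and
  $B_0=B(X,Y)$. By (3), there is a complex subspace $V\leq M_k^l$ of dimension
  $j$ on which
  \[
    |A_0^*\Lambda|^2-t^{-2}|B_0^*\Lambda|^2\geq c|\Lambda|^2.
  \]
  Thus $|A_0^*\Lambda|^2\geq c|\Lambda|^2$ and
  $|B_0^*\Lambda|\leq tR_1|\Lambda|$ on $V$. Together with (1) and (2), the
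  second inequality shows that $(X,(Y,\Lambda))\in\Sigma$ whenever
  $\Lambda\in V$ and $|\Lambda|\leq\sqrt k$.

  The real quadratic form $|\re(A_0^*\Lambda)|^2-\frac12|A_0^*\Lambda|^2$ on $V$
  changes sign when $\Lambda$ is multiplied by $\sqrt{-1}$. It is therefore
  non-negative on a real subspace of dimension $j$, and on this subspace
  $|\re(A_0^*\Lambda)|^2\geq\frac c2|\Lambda|^2$. Consequently the set
  \[
    \{\xi(X,W):(X,W)\in\Sigma\}
  \]
  contains a ball of radius $\sqrt{ck/2}$ in some $j$-dimensional subspace of
  $\R^a$. In particular, $j\leq a$ unless $\cB_k(t)$ is empty.

  By the Cauchy--Binet formula, the sum of the volumes of the projections of
  this ball onto the $j$-dimensional coordinate subspaces is at least the volume
  of the ball. Fubini's theorem and Lemma~\ref{lem-sard} give
  \[
    \vol(\cB_k(t))\,\kappa_j\,(ck/2)^{j/2}
    \leq\sum_{|J|=j}\vol(\pi_J(\Sigma))
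    \leq2^{a+b}(2d)^{a+b+j}(6t)^j\rho^{a+j}\kappa_{a-j}\kappa_j^2.
  \]
  The ratio $\rho/\sqrt{ck/2}$ is constant. Also
  $\kappa_{a-j}\kappa_j\leq2^{a/2}\kappa_a$, because a product of two unit balls
  lies in a ball of radius $\sqrt2$. Hence
  \[
    \vol(\cB_k(t))\leq C_1^{k^2}t^j\rho^a\kappa_a
  \]
  for a constant $C_1$ independent of $k$ and $t$. The joint GUE density is at
  most $(k/2\pi)^{a/2}$, and $\kappa_a\leq(2\pi\mathrm{e}/a)^{a/2}$. So the
  probability in \eqref{eq-probability} is at most
  $C_1^{k^2}t^j(\mathrm{e}C_0^2/h)^{a/2}$, which proves the claim.
  \medskip

  \noindent\textbf{Step 3: the contradiction.}
  Fix $t\in(0,1)$ with $Ct^{\delta/2}\leq1/2$. By \eqref{eq-probability} and the
  Borel--Cantelli lemma, there is a sample of the matrices $X_i^{(k)}$, one
  sequence for every generator of $M$, which has the convergence properties in
  (b) and for which $X^{(k)}=(X_1^{(k)},\ldots,X_h^{(k)})$ lies in $\cB_k(t)$
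  for only finitely many $k$.

  Let $\omega$ be a non-principal ultrafilter. The assignment
  $x_i\mapsto(X_i^{(k)})_k$ extends to a trace preserving embedding of $M$ into
  the tracial ultraproduct $\prod_\omega M_k$. Represent each $y_i$ by a
  sequence $(Y_i^{(k)})_k$ of matrices of norm at most $R$. Condition (1) holds
  for all large $k$. Since $P(x,y)=0$, condition (2) holds for $\omega$-almost
  all $k$.

  The operator $Z\mapsto uZv$ on $M_k$ has trace $\Tr(u)\Tr(v)$. Hence
  $k^{-2}\Tr(H_t(X^{(k)},Y^{(k)})^s)$ converges along $\omega$ to the trace of
  $H_t^s$, for every $s\in\N$. These operators are uniformly bounded, and so
  their eigenvalue counting measures, divided by $k^2$, converge weakly along
  $\omega$ to the spectral distribution of $H_t$. By \eqref{eq-spectral},
  condition (3) also holds for $\omega$-almost all $k$. Thus
  $X^{(k)}\in\cB_k(t)$ for infinitely many $k$, which is a contradiction.
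\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-derivations}]
  \textbf{(i).} Start with the free left $\cU$-module on symbols $[z]$, for
  $z\in M$. Let $\Omega$ be its quotient by the relations
  \[
    \sum_i\partial_iP(z)[z_i]=0,
  \]
  where $z$ is a tuple of distinct elements of $M$ and $P$ is a polynomial with
  $P(z)=0$. These include the relations expressing linearity and the Leibniz
  rule. So every module homomorphism $F\colon\Omega\to\cU$ defines a derivation
  $D(z)=F([z])$.

  Suppose that a finite sum $\sum_ic_i[x_i]$ vanishes in $\Omega$. In the free
  module, this sum is a linear combination of finitely many relations, coming
  from polynomials $P_1,\ldots,P_l$. Let $L\in\cU^{1\times l}$ be the row of
  coefficients. Let $x=(x_1,\ldots,x_h)$ include all the generators that occur,
  and let $y$ list the other elements of $M$ that occur. Comparing coefficients,
  we obtain $LB=0$ and $LA=(c_1,\ldots,c_h)$. By
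  Proposition~\ref{prop-jacobian}, every $c_i$ is zero.

  The symbols $[x_i]$ therefore generate a free submodule of $\Omega$. Since
  $\cU$ is injective, the assignment $[x_i]\mapsto\zeta_i$ extends to a module
  homomorphism $\Omega\to\cU$.
  \medskip

  \noindent\textbf{(ii).} For $z\in M$, put $\Delta(z)=z\otimes1-1\otimes z^{\op}$.
  If $z$ is normal with atomless distribution, then $\Delta(z)$ is invertible in
  $\cU$. If $z$ commutes with $x_i$, then applying a derivation $D$ to
  $x_iz=zx_i$ gives
  \[
    \Delta(x_i)D(z)=\Delta(z)D(x_i).
  \]
  Choose Haar unitaries $g_1\in W^*(x_1)$ and $g_2\in W^*(x_2)$. By part (i),
  there is a derivation $D$ with $D(x_1)=0$ and
  $D(x_2)=\Delta(g_2)^{-1}\Delta(x_2)$. Then $D(g_1)=0$ and $D(g_2)=1\otimes1$.

  The unitaries $g_1$ and $g_2$ generate a free group whose elements are
  orthonormal. For $s\geq1$, let $w_s=(g_1g_2)(g_1^2g_2)\cdots(g_1^sg_2)$, and
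  write $w_s=u_ig_2v_i$ at the $i$th occurrence of $g_2$. Then
  \[
    T_s:=D(w_s)=\sum_{i=1}^su_i\otimes v_i^{\op}.
  \]
  For $i<j$ we have $u_i^{-1}u_j=g_2g_1^{i+1}\cdots g_2g_1^j$. So the elements
  $u_i^{-1}u_j$ with $i\neq j$ are distinct and non-trivial. It follows that
  $T_s^*T_s$ has trace $s$, and that its square has trace
  $s^2+s(s-1)\leq2s^2$. By the Paley--Zygmund inequality, the spectral
  projection of $T_s^*T_s$ for $[s/2,\infty)$ has trace at least $1/8$. Thus
  $w_s/\sqrt s\to0$ in norm, whereas $D(w_s/\sqrt s)$ does not tend to $0$ in
  measure.
  \medskip

  \noindent\textbf{(iii).} The derivations $M\to\cU$ form a right $\cU$-module.
  By part (i), this module maps onto $\cU^h$ for every finite $h\leq n$. The
  inner derivations form a quotient of $\cU$, and so have dimension at most $1$.
  The result follows from Thom's description of
  $\beta_1^{(2)}(M)$~\cite{Thom}, quoted in the introduction.
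\end{proof}

\subsection{Discontinuous homomorphisms}\label{subsection-discontinuous}

A \textit{Polish bimodule} over $M$ is a Polish complex vector space $E$ with an
$M$-bimodule structure such that both actions $(M)_1\times E\to E$ are jointly
continuous. An example is $\cU$, since strong convergence of a bounded sequence
$z_n$ implies convergence of $z_n\otimes1$ and $1\otimes z_n^{\op}$ in measure.
We say that $M$ \textit{has a discontinuous derivation} if some derivation from
$M$ to a Polish bimodule is not continuous for the norm topology on $M$.

The proof of part (i) below is an additive form of the argument behind property
\textbf{X}: continuity passes from a corner to the whole algebra by
multiplication with fixed elements on both sides.

\begin{prop}\label{prop-discontinuous}
  Suppose that $M$ has a discontinuous derivation. Then the following hold:
  \begin{enumerate}[\rm (i)]
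    \item every matrix algebra $M_s(M)$, and every non-zero corner $pMp$, has a
      discontinuous derivation;
    \item $\U(M)$ and $\PU(M)$ have discontinuous homomorphisms to Polish
      groups, and $(M)_1$ has a discontinuous homomorphism to a Polish monoid.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $D\colon M\to E$ be a discontinuous derivation.
  \medskip

  \noindent\textbf{(i).} For $M_s(M)$, apply $D$ to each entry, with values in
  $M_s(E)$. For $pMp$, use the derivation $y\mapsto pD(y)p$ with values in $pEp$.
  Suppose that the latter is continuous. Since
  \[
    D(y)=D(p)y+pD(y)p+yD(p)\qquad(y\in pMp),
  \]
  the restriction of $D$ to $pMp$ is then continuous. Choose finitely many
  partial isometries $v_i$ with $v_i^*v_i\leq p$ and $\sum_iv_iv_i^*=1$. Every
  $z\in M$ equals $\sum_{i,j}v_iz_{ij}v_j^*$, where $z_{ij}=v_i^*zv_j\in pMp$.
  Hence
  \[
    D(z)=\sum_{i,j}\big(D(v_i)z_{ij}v_j^*+v_iD(z_{ij})v_j^*
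      +v_iz_{ij}D(v_j^*)\big)
  \]
  depends continuously on $z$, which is a contradiction.
  \medskip

  \noindent\textbf{(ii).} The space $S=(M)_1\times E$ is a Polish monoid under
  \[
    (x,\zeta)(y,\zeta')=(xy,\ x\zeta'+\zeta y).
  \]
  Its submonoid $H=\U(M)\times E$ is a Polish group, with
  $(u,\zeta)^{-1}=(u^*,-u^*\zeta u^*)$. The map $\phi(x)=(x,D(x))$ is a
  homomorphism from $(M)_1$ to $S$ that sends $\U(M)$ into $H$.

  Since $D$ is linear and discontinuous, there are self-adjoint contractions
  $y_n$ with $\|y_n\|\to0$ and $D(y_n)\not\to0$. The unitaries
  $u_n=(1-y_n^2)^{1/2}+\sqrt{-1}\,y_n$ and their adjoints tend to $1$ in norm,
  and $u_n-u_n^*=2\sqrt{-1}\,y_n$. Replacing every $u_n$ by $u_n^*$ if necessary,
  we have $D(u_n)\not\to0$. So $\phi$ is discontinuous on $\U(M)$, and hence on
  $(M)_1$.

  Finally, $\phi$ maps the scalar unitaries onto a compact central subgroup $T$
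  of $H$, and so it induces a homomorphism $\PU(M)\to H/T$. The images of the
  $u_n$ do not tend to the identity, since $\lambda_nD(u_n)\not\to0$ for every
  sequence of scalars $\lambda_n$ of modulus $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(iii)]
  By Theorem~\ref{thm-derivations}(ii), $L(\F_2)$ and $L(\F_\infty)$ have
  discontinuous derivations. If $1<r<\infty$, then $L(\F_r)$ is isomorphic to a
  corner of a matrix algebra over $L(\F_2)$~\cite{Dykema, Radulescu}. The result
  follows from Proposition~\ref{prop-discontinuous}.
\end{proof}

\subsection{Open questions}\label{subsection-questions}

The proof of Proposition~\ref{prop-jacobian} requires that typical tuples of
random matrices extend to approximate representations of the whole of $M$. It
therefore says nothing about the hyperfinite factor.

\begin{question}
  Does the unitary group of the hyperfinite $\mathrm{II}_1$ factor have
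  automatic continuity? Is there any $\mathrm{II}_1$ factor with separable
  predual whose unitary group does?
\end{question}

By Theorem~\ref{thm-main}(ii), only the norm topology needs to be considered in
the previous question.

\begin{question}
  Is $\beta_1^{(2)}(L(\F_2))$ infinite?
\end{question}

\end{document}
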